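\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\tE}{\widetilde{\mathbb E}}
\newcommand{\tP}{\widetilde{\mathbb P}}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\dd}{\mathrm d}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
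\newcommand{\ra}{\rangle}

\title{A L\'evy--Khintchine theorem for continuum directed polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study families of random measures on paths in $\R^d$ that average to Brownian bridge measures, concatenate, are independent in disjoint regions of space-time, are invariant under translations and shears, and are stochastically continuous. We assume no driving noise and no moment beyond the first. We prove that if $d=1$ or $d=2$, every such family is the polymer of a stochastic heat equation with multiplicative L\'evy white noise. If $d=1$, the noise consists of a Gaussian part and positive jumps; this gives an axiomatic characterization of the KPZ equation. If $d=2$, there is no Gaussian part, and the small jumps satisfy exactly the existence condition $\int_0^1z^2|\log z|\,\lambda(\dd z)<\infty$ of Berger, Chong and Lacoin. If $d\ge3$, we obtain the analogous conclusion under a logarithmic rate of continuity.
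\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the stochastic heat equation (SHE)
\begin{equation}\label{she}
\partial_tu=\tfrac12\Delta u+u\,\xi ,
\end{equation}
where $\xi$ is a white noise on $\R\times\R^d$. When $\xi$ is Gaussian, there is a function-valued solution only if $d=1$. Its logarithm is then the Cole--Hopf solution of the KPZ equation, and the fundamental solution is the partition function of the continuum directed polymer \cite{AKQ14,BC95}. Berger and Lacoin \cite{BL22} and Berger, Chong and Lacoin \cite{BCL23} showed that L\'evy noises with positive jumps give continuum polymers in every dimension. Some of these are scaling limits of heavy-tailed lattice models \cite{BL21}.

We ask whether this list is complete. The polymers above share a few structural properties that can be stated without mentioning $\xi$ or \eqref{she}. We prove that in dimensions one and two, these properties force both the noise and the equation to exist.

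\subsection{Continuum polymers}
Let $\rho(t,x)=(2\pi t)^{-d/2}e^{-|x|^2/2t}$. For $s<t$, let $\bQ_{s,t}^{x,y}$ be the Brownian bridge measure on $C([s,t],\R^d)$ from $x$ to $y$, with total mass $\rho(t-s,y-x)$. We consider families $M=(M_{s,t}^{x,y})$ of random finite measures on these path spaces, jointly measurable in $(x,y)$ and the randomness. The total mass of $M_{s,t}^{x,y}$ is the \emph{point-to-point partition function} $Z_{s,t}(x,y)$. We set
\[
W_{s,t}(x,y):=\frac{Z_{s,t}(x,y)}{\rho(t-s,y-x)},\qquad W_t:=W_{0,t}(0,0).
\]
For an open set $U\subset\R\times\R^d$, let $\cF_U$ be the completed $\sigma$-field generated by the restrictions of all the $M_{s,t}^{x,y}$ to the paths $\gamma$ with $(r,\gamma_r)\in U$ for every $r\in(s,t)$.

\begin{definition}\label{def}
The family $M$ is a \emph{continuum polymer} if the following hold.
\begin{itemize}
\item[(P1)] \emph{Mean.} $\E[M_{s,t}^{x,y}]=\bQ_{s,t}^{x,y}$.
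\item[(P2)] \emph{Concatenation.} For all $s<r<t$ and $x,y$, a.s.\ $M_{s,t}^{x,y}=\int M_{s,r}^{x,u}\otimes M_{r,t}^{u,y}\,\dd u$.
\item[(P3)] \emph{Locality.} If $U$ and $V$ are disjoint, then $\cF_U$ and $\cF_V$ are independent.
\item[(P4)] \emph{Invariance.} The law of the family $M_{s,t}^{x,y}/\rho(t-s,y-x)$ is invariant under the maps $(t,x)\mapsto(t+\tau,x+a+vt)$, acting on endpoints and paths.
\item[(P5)] \emph{Continuity.} $W_t\to1$ in probability as $t\to0$.
\end{itemize}
\end{definition}

These are multiplicative versions of the axioms of a L\'evy white noise. They include no continuity of sample paths in time, no correlation inequality, and no reflection or rotation symmetry.

\subsection{L\'evy polymers}
Let $\sigma\ge0$ and let $\lambda$ be a measure on $(0,\infty)$ with $\int (z\wedge z^2)\,\lambda(\dd z)<\infty$. The centered L\'evy white noise $\xi$ with characteristics $(\sigma,\lambda)$ is defined by
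\[
\E[e^{i\xi(\psi)}]=\exp\int\Big(-\tfrac12\sigma^2\psi^2+\int(e^{iz\psi}-1-iz\psi)\,\lambda(\dd z)\Big)\dd t\,\dd x .
\]
Its atoms $(t,x,z)$ form a Poisson process of intensity $\dd t\,\dd x\,\lambda(\dd z)$. We call $\xi$ and $(\sigma,\lambda)$ \emph{admissible} if $d=1$, or if $d\ge2$ and
\begin{equation}\label{adm}
\sigma=0,\qquad\int_{(0,1)}z^{1+2/d}|\log z|\,\lambda(\dd z)<\infty .
\end{equation}
For $\sigma=0$ and $a>0$, put
\begin{equation}\label{trunc}
Z^{\xi,a}_{s,t}(x,y):=e^{-(t-s)\int_{[a,\infty)}z\lambda(\dd z)}\sum\ \prod_{i=1}^mz_i\prod_{i=1}^{m+1}\rho(t_i-t_{i-1},x_i-x_{i-1}).
\end{equation}
The sum is over $m\ge0$ and all sequences of atoms with $z_i\ge a$ and $s<t_1<\dots<t_m<t$. We use $(t_0,x_0)=(s,x)$ and $(t_{m+1},x_{m+1})=(t,y)$.

\begin{theorema}[{\cite[Theorems 2.1 and 2.5]{BCL23}}]\label{thA}
If $\xi$ is admissible and $\sigma=0$, then $Z^{\xi,a}_{s,t}(x,y)$ converges a.s.\ and in $L^1$ as $a\to0$. The limit $Z^\xi_{s,t}(x,y)$ is positive, and is a mild solution of \eqref{she} started from $\delta_x$ at time $s$.
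\end{theorema}

If $d=2$ and the integral in \eqref{adm} diverges, the limit is zero \cite{BL22}. If $d=1$, a Gaussian part can be added. In Section~\ref{sec:levy} we associate a continuum polymer $M^\xi$, with partition function $Z^\xi$, to every admissible noise. We call it the \emph{L\'evy polymer}.

\subsection{Flows without a driving noise, and earlier characterizations}
For products of random matrices of fixed size, independent increments lead to a stochastic differential equation driven by a L\'evy process. In infinite dimensions this can fail, because a flow may generate a \emph{black noise}, which contains no L\'evy process at all \cite{Tsi04}. This happens for flows of positive kernels whose mean is the heat kernel. In $d=1$, sticky flows are an example \cite{LR04}. In $d=2$, the critical stochastic heat flow \cite{CSZ23} has polymer measures \cite{CM24} and is a black noise \cite{GT25}. The kernels of these two examples are singular measures (see \cite{CSZ25} for the second), so they fall outside Definition~\ref{def}. Part of our task is to show that nothing of this kind happens for kernels with densities.

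The closest earlier results are due to Tsai \cite{Tsa24} and Parekh \cite{Par24}. Tsai characterized the critical stochastic heat flow by the flow property, independent increments and the values of its first four moments. Parekh treated the Gaussian SHE in $d=1$ in the same spirit. These theorems recognize one given flow from its moments. A L\'evy polymer with jumps has no moment of order $1+2/d$ \cite{CK19}, and may have no moment of any order above one, so a classification needs other methods.

\section{Main results}

\subsection{The classification}

\begin{theorem}[Dimensions one and two]\label{main}
Let $d\in\{1,2\}$ and let $M$ be a continuum polymer. Then there is an admissible L\'evy white noise $\xi$, measurable with respect to $M$, such that $M$ is a version of $M^\xi$. Conversely, every L\'evy polymer is a continuum polymer, and distinct admissible pairs $(\sigma,\lambda)$ give distinct laws.
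\end{theorem}

Thus the planar polymers of Theorem~\ref{thA} are the only ones. The condition \eqref{adm} was found in \cite{BCL23} as the condition for one approximation scheme to converge. In the plane it is a consequence of the axioms.

\begin{theorem}[Higher dimensions]\label{high}
Let $d\ge3$ and let $M$ be a continuum polymer such that
\begin{equation}\label{rate}
\E|W_t-1|=O(|\log t|^{-2d})\qquad\text{as }t\to0 .
\end{equation}
Then $M$ is a version of $M^\xi$ for an admissible noise $\xi$, measurable with respect to $M$.
\end{theorem}

\begin{rem}
Theorem~\ref{high} is not a complete classification, since we prove nothing when \eqref{rate} fails. The $\alpha$-stable polymers with $1<\alpha<1+2/d$ satisfy \eqref{rate} with a polynomial rate, by the moment bound in \cite[Section 6.5]{BCL23}. In all dimensions, (P1) leaves out the noises with infinite mean that are also treated in \cite{BCL23}.
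\end{rem}

\subsection{Consequences}
If $d\le2$, every continuum polymer is invariant in law under time reversal and Euclidean isometries, and generates a classical noise. We also obtain the following.

\begin{cor}\label{cor}
Let $M$ be a continuum polymer.
\begin{itemize}
\item[(i)] If $d=1$ and $\E[W_t^3]<\infty$ for some $t$, then $Z$ solves \eqref{she} with a Gaussian white noise (possibly zero), so $\log Z$ solves the KPZ equation.
\item[(ii)] If $d=2$ and $\E[W_t^2]<\infty$ for some $t$, then $M$ is deterministic.
\item[(iii)] If $d\le2$ and $M$ is not deterministic, it is strongly intermittent: for all $p\in(0,1)$ we have $\limsup_{t\to\infty}t^{-1}\log\E[W_t^p]<0$.
\end{itemize}
\end{cor}

\begin{proof}
By Theorem~\ref{main}, $M=M^\xi$. Averaging over the Gaussian part of $\xi$ gives the polymer with characteristics $(0,\lambda)$, by \eqref{S} below. If $\lambda\ne0$, that polymer has an infinite moment of order $1+2/d$ and is strongly intermittent; see \cite[Theorem 3.1]{CK19} and \cite[Section 2.3]{BCL23}. Both facts pass to $M$ by Jensen's inequality. If $\lambda=0$ and $\sigma>0$, the limit in (iii) is $\sigma^4(p^3-p)/24$ \cite{DT21}.
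\end{proof}

\subsection{Methods and overview of the paper}
A priori, the kernels $Z_{s,t}$ are only integrable. When two of them are composed, their peaks could meet and create new randomness at every scale. We rule this out in two ways.

\smallskip
$\bullet$ If $d=1$ (Section~\ref{sec:one}), we show that small fluctuations must grow under coarse-graining. This turns (P5) into a polynomial rate. A sewing argument, in the spirit of \cite{Le20}, then constructs $\xi$ and identifies $Z$.

\smallskip
$\bullet$ If $d\ge2$ (Section~\ref{sec:two}), there is no polynomial rate in general. We use the size-biased measure, as in \cite{BL22,BCL23}. Two Brownian paths do not meet, so size-biasing can only add mass, on the paths that touch a distinguished path. In the plane, the finiteness of the added mass gives a Dini condition. We deduce that the contacts occur at finitely many atoms, and these atoms determine the noise.

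\smallskip
Section~\ref{sec:prelim} contains the tools common to both cases.

\section{Preliminary tools}\label{sec:prelim}

\subsection{Kernels}
We regard $Z_{s,t}$ as an integral kernel and write compositions as products. Let $P_t$ be the heat semigroup, and set $A_{s,t}:=Z_{s,t}-P_{t-s}$ and $\la\mu,Kf\ra:=\iint\mu(x)K(x,y)f(y)\,\dd x\,\dd y$. When only lengths matter we write $Z_h$ and $A_h$. The factors of a product always live on consecutive time intervals, so they are independent.

By (P4), $W_{s,t}(x,y)$ has the law of $W_{t-s}$. By (P1) and (P5),
\[
\eta(t):=\sup_{h\le t}\E|W_h-1|\longrightarrow0\qquad\text{as }t\to0 .
\]
Averaging over one factor $Z_h$ of a product replaces it by $P_h$. In $L^1$, this changes the product by at most $\eta(h)$ times its mean. Applying this near the two ends of $[s,t]$ shows that $Z_{s,t}(x,y)$ is $L^1$-continuous in all its arguments. By (P2), $Z$ determines $M$.

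We shall twice use the partition of $(0,h)$ given by
\begin{equation}\label{whit}
t_i:=2^{i-1}h\ \ (i\le0),\qquad t_i:=h-2^{-i-1}h\ \ (i\ge0),\qquad\ell_i:=t_{i+1}-t_i .
\end{equation}
Each length $2^{-j}h$ with $j\ge2$ occurs twice, and $[t_i,t_{i+1}]$ is at distance at least $\ell_i$ from $0$ and $h$.

\subsection{L\'evy polymers satisfy the axioms}\label{sec:levy}
Given a path $\gamma$ on $[s,t]$, let
\[
\Pi_\gamma:=\sigma^2\int_s^t\delta_{(r,\gamma_r)}\,\dd r+\sum z\,\delta_{(r,\gamma_r)},
\]
where the sum is over a Poisson process of points $(r,z)$ of intensity $\dd r\,z\lambda(\dd z)$, independent of $\xi$. The next statement is a form of the size-bias formula of \cite{BL22,BCL23}. In the Gaussian case, the use of such a formula as a definition goes back to \cite{Sha16,QRV22}.

\begin{proposition}\label{prop:levy}
For admissible $\xi$, there is a $\xi$-measurable family $M^\xi$, unique up to versions, such that for all endpoints and all $F\ge0$,
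\begin{equation}\label{bias}
\E\int F(\xi,\gamma)\,M^\xi(\dd\gamma)=\int\E[F(\xi+\Pi_\gamma,\gamma)]\,\bQ(\dd\gamma).
\end{equation}
It is a continuum polymer, and its partition function is $Z^\xi$.
\end{proposition}

\begin{proof}
Put $V(u):=i\sigma^2u+\int z(e^{iuz}-1)\lambda(\dd z)$. Then \eqref{bias} is equivalent to
\begin{equation}\label{S}
\E\big[M^\xi(G)\,e^{i\xi(\psi)}\big]=\E[e^{i\xi(\psi)}]\int G(\gamma)\,e^{\int_s^tV(\psi(r,\gamma_r))\dd r}\,\bQ(\dd\gamma)
\end{equation}
for all bounded $G$ and all bounded, compactly supported $\psi$. This identity determines $M^\xi(G)$.

We first check \eqref{S} for $G=1$, with $Z^\xi$ on the left. If $\sigma=0$, apply Mecke's formula to \eqref{trunc} and use Theorem~\ref{thA}. If $d=1$, let $\xi_<$ be the Gaussian part plus the compensated jumps smaller than one. The chaos series for \eqref{she} with noise $\xi_<$ converges in $L^2$, with $\mathrm{Var}(W_t)=O(\sqrt t)$, by the computation in \cite[Remark 6.2]{BCL23}. It satisfies \eqref{S} term by term. The full solution is \eqref{trunc} with $a=1$ and with $Z^{\xi_<}$ in place of $\rho$, and Mecke's formula applies again.

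Hence the $\xi$-marginal of the measure on the right of \eqref{bias} is $Z^\xi\,\dd\P$. Disintegrating this measure defines $M^\xi$. Properties (P1), (P2) and (P4) follow from \eqref{S} and uniqueness. If $G$ is carried by paths in $U$, the integral in \eqref{S} depends only on $\psi\ind_U$. Then $M^\xi(G)$ equals its conditional expectation given the noise in $U$, which gives (P3).

The jumps of size at least one change $W_t$ by $O(t)$ in $L^1$, so it is enough to prove (P5) without them. For $d=1$ use the variance bound. For $d\ge2$ and $1<p<1+2/d$, \cite[Proposition 6.3]{BCL23} bounds $\|W_t\|_p$ by a series that tends to $1$ when first $t$ and then its cutoff parameter tend to $0$. Since $\E[W_t]=1$, (P5) follows.
\end{proof}

\subsection{Reading the noise off the polymer}
Let $\phi$ be a continuous compactly supported function on $\R\times\R^d$, or the indicator of a box. For any continuum polymer, define
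\begin{equation}\label{xid}
\xi_\delta(\phi):=\sum_{k\in\mathbb Z}\la\phi(k\delta,\cdot),A_{k\delta,(k+1)\delta}1\ra .
\end{equation}

\begin{lemma}\label{lem:rec}
Let $M=M^\xi$. If $\xi_\delta(\phi)$ is uniformly integrable along a sequence $\delta\to0$, then it converges to $\xi(\phi)$ weakly in $L^1$ along this sequence. In particular, $\xi(\phi)$ is $M$-measurable.
\end{lemma}

\begin{proof}
For continuous compactly supported $\psi$, \eqref{S} gives
\[
\E[\xi_\delta(\phi)e^{i\xi(\psi)}]\longrightarrow\E[e^{i\xi(\psi)}]\int\phi\,V(\psi)\,\dd t\,\dd x=\E[\xi(\phi)e^{i\xi(\psi)}].
\]
Every weak limit point is $\xi$-measurable, and therefore equals $\xi(\phi)$.
\end{proof}

Sections~\ref{sec:one} and~\ref{sec:two} both prove this uniform integrability, along a sequence that depends only on the law of $M$. So the law of $M^\xi$ determines that of $\xi$. With Proposition~\ref{prop:levy}, this gives the last sentence of Theorem~\ref{main}.

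\section{Dimension one}\label{sec:one}

In this section $d=1$ and $M$ is a continuum polymer.

\subsection{A norm and three lemmas}
For $w\ge1$ and a random variable $X$, let
\[
\|X\|_{[w]}:=\inf\{\|X'\|_2+w\|X''\|_1:\ X=X'+X''\}.
\]
This norm is contracted by conditional expectations, depends only on the law of $X$, and lies between $\|X\|_1$ and $w\|X\|_1$. For independent $X$ and $Y$ we have $\|XY\|_{[w]}\le\|X\|_{[w]}\|Y\|_{[w]}$: put $X'Y'$ in $L^2$ and the other three terms in $L^1$. For a random kernel $K$ on an interval of length $h$, set
\[
\|K\|_{[w]}:=\sup_{x,y}\|K(x,y)\|_{[w]}/\rho(h,y-x).
\]
By Minkowski's inequality, this norm is submultiplicative for independent kernels.

Fix $\kappa=1/100$. We use the smoothed fluctuations
\[
S_h:=P_{\kappa h}A_hP_{\kappa h},\qquad X_h:=\frac{S_h(0,0)}{\rho((1+2\kappa)h,0)}\ge-1,\qquad s_w(h):=\sup_{h'\le h}\|X_{h'}\|_{[w]} .
\]
By (P4), $\|S_h\|_{[w]}=\|X_h\|_{[w]}$. The first lemma says that smoothed fluctuations control rough ones.

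\begin{lemma}\label{lem:gap}
If $\|A_{h'}\|_{[w]}\le\frac14$ for all $h'\le h$, then
\[
\|Z_hA_hZ_h\|_{[w]}\le16\,s_w(2h)\qquad\text{and}\qquad\|A_h\|_{[w]}\le40\sum_{j\ge1}s_w(2^{-j}h).
\]
\end{lemma}

\begin{proof}
Let $a(h):=\|Z_hA_hZ_h\|_{[w]}$. Cut the two outer intervals into thirds. With all unmarked factors of length $h/3$,
\[
Z_hA_hZ_h=(ZAZ)A_hZ_h+(ZPZ)A_h(ZAZ)+Z\,(PZA_hZP)\,Z .
\]
The last bracket is $PA_{5h/3}P$ minus one of its conditional expectations. Every factor $Z$ has norm at most $\frac54$. Hence $a(h)\le\frac34a(h/3)+4s_w(2h)$, and iteration gives the first bound.

For the second, write $A_h=\sum_iZ_{0,t_i}A_{t_i,t_{i+1}}P_{h-t_{i+1}}$ with the times \eqref{whit}. The $i$th term has norm at most $\frac54a(\ell_i)$.
\end{proof}

The second lemma says that large fluctuations are rare, because they would be visible at a larger scale.

\begin{lemma}\label{lem:tail}
For small $h$ and $1\le u\le h^{-1/2}$, we have $\E(X_h-u)_+\le Cu^{-2}$. Consequently
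\begin{equation}\label{clip}
\|X_h\|_{[h^{-3/4}]}\le\|X_h\wedge u\|_2+C(u^{-1/2}+h^{1/4}).
\end{equation}
\end{lemma}

\begin{proof}
Let $m\ge1$ be an integer with $\eta(2mh)\le\frac14$. Consider the martingale $Y_k:=Z_{0,kh}1(0)$ and the events $G_k:=\{\max_{j\le k}Y_j\le2\}$, for $m\le k<2m$. Doob's inequality gives $\P(G_k^c)\le\frac14$, so $\E[Z_{0,kh}(0,x);G_k]\ge\frac12\rho(kh,x)$. By optional stopping, and then by Jensen's inequality applied to the past,
\begin{equation}\label{over}
1\ge\sum_k\E[(Y_{k+1}-2)_+;G_k]\ge\sum_k\E\big(\tfrac12\la\rho(kh,\cdot),Z_h1\ra-2\big)_+ .
\end{equation}
For all $x$ we have $\sum_{|j|\le\sqrt m}\rho(\kappa h,x-j\sqrt h)\le C\sqrt m\,\rho(kh,x)$. Therefore
\[
\tfrac12\la\rho(kh,\cdot),Z_h1\ra\ge cm^{-1/2}\sum_{|j|\le\sqrt m}(1+X_h^{(j)}),
\]
where $X_h^{(j)}$ is the translate of $X_h$ by $j\sqrt h$. The function $(\cdot-2)_+$ is superadditive on $[0,\infty)$. So \eqref{over} gives $\E(X_h-C\sqrt m)_+\le C/m$, which is the first claim after a change of constants.

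For \eqref{clip}, write $X_h=X_h\wedge u+(X_h\wedge h^{-1/2}-u)_++(X_h-h^{-1/2})_+$. The second term has second moment at most $C/u$, and the third has mean at most $Ch$.
\end{proof}

The third lemma uses locality. Call a kernel on an interval \emph{elementary} if it is a signed sum of a bounded number of products of kernels $Z$ and $P$.

\begin{lemma}\label{lem:avg}
Let $J_k$ be intervals of length $h$, each meeting a bounded number of the others. Let $K_k$ be centered elementary kernels on $J_k$ with $\|K_k\|_{[w]}\le b$. Let $f_k$ be deterministic functions and $F_k(x)^2:=\int f_k(x,y)^2\rho(h,y-x)\dd y$. Then for every $R\ge1$ we can write $\sum_k\iint f_kK_k=X'+X''$, with
\[
\|X'\|_2\le Cb\Big(R\sqrt h\sum_k\|F_k\|_2^2\Big)^{1/2},\qquad\|X''\|_1\le C\Big(\frac bw+e^{-R^2/4}\Big)\sum_k\|F_k\|_1 .
\]
\end{lemma}

\begin{proof}
Cut the $x$-axis into intervals $U_j$ of length $R\sqrt h$. Let $V_{kj}$ be the part of $\iint f_kK_k$ with $x\in U_j$, and let $m_{kj}:=\int_{U_j}F_k$. Then $\|V_{kj}\|_{[w]}\le b\,m_{kj}$. By Cauchy--Schwarz, the paths that leave the tripled interval $3U_j$ contribute at most $Ce^{-R^2/4}m_{kj}$ in $L^1$. Up to this error, we may replace $V_{kj}$ by its conditional expectation given the $\sigma$-field of the open box $J_k\times3U_j$. We split the result into two centered parts that are measurable for the same $\sigma$-field. The first has $L^2$ norm at most $Cb\,m_{kj}$, and the second has $L^1$ norm at most $Cb\,m_{kj}/w$. By (P3), the boxes fall into a bounded number of independent families. Finally, $m_{kj}^2\le R\sqrt h\int_{U_j}F_k^2$.
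\end{proof}

\subsection{A polynomial rate}

\begin{proposition}\label{prop:rate}
For small $h$ we have $\|A_h\|_{[h^{-3/4}]}\le Ch^{1/5}$.
\end{proposition}

\begin{proof}
Let $\eps(t):=\max(t^{1/5},\sup_{h\le t}\|X_h\|_{[h^{-3/4}]})$. By \eqref{clip} and (P5), $\eps(t)\to0$ as $t\to0$. We claim that there is $c>0$ such that, for every integer $L\ge1$ and all $\eps$ small enough depending on $L$,
\begin{equation}\label{grow}
\eps(t)\le\eps\le2\|X_t\|_{[t^{-3/4}]}\quad\Longrightarrow\quad\|X_{Lt}\|_{[(Lt)^{-3/4}]}\ge cL^{1/4}\eps .
\end{equation}
This implies the proposition. Fix $L$ with $cL^{1/4}\ge L^{1/5}$ and $L\ge2$. Then $\eps(Lt)\ge L^{1/5}\eps(t)$ for small $t$. Indeed, this is trivial if $\eps(t)=t^{1/5}$, and otherwise we apply \eqref{grow} at a time that nearly attains the supremum. Hence $\eps(t)\le Ct^{1/5}$, and so $s_w(h)\le Ch^{1/5}$ whenever $w\le h^{-3/4}$. For fixed $w$, the function $h\mapsto\|A_h\|_{[w]}$ is continuous and vanishes at $0$. By Lemma~\ref{lem:gap}, it stays below $Ch^{1/5}$ on $(0,h_0\wedge w^{-4/3}]$, with $C$ and $h_0$ independent of $w$.

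We now prove \eqref{grow}. The symbol $o(\cdot)$ refers to $\eps\to0$ with $L$ fixed. Set
\[
K:=\lceil\eps^{-1/100}\rceil,\quad h:=t/K,\quad R:=\log(1/\eps),\quad u:=\eps^{-9/4},\quad w:=\eps^{-10/3},\quad w_0:=\eps^{-15/4}.
\]
Since $t\le\eps^5$, we have $u\le t^{-1/2}$, $w_0\le t^{-3/4}$ and $w\le(Lt)^{-3/4}$. Let $n\in\{K,LK\}$.

\smallskip\noindent
\emph{Step 1. Linearization.} Cut an interval of length $nh$ into $n$ blocks, and write $P_h+A^{(k)}$ for the kernel of the $k$th block. Expanding the product writes $S_{nh}$ as a sum over the nonempty sets $I$ of blocks that carry a factor $A^{(k)}$.

Group the sets with $|I|\ge15$ according to their first $15$ elements. The elements of rank $2,5,8,11,14$ are the centers of five disjoint triples of blocks. Consider the product with $A$ at these five places and $Z$ elsewhere. By Lemma~\ref{lem:gap} with $w=1$, its $L^1$ norm is at most $C\eps^5$. The sum over the group is obtained from this product by averaging over some blocks and centering ten others. So the sets with $|I|\ge15$ contribute at most $Cwn^{15}\eps^5=o(\eps)$ in the norm $\|\cdot\|_{[w]}$.

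A \emph{run} of $I$ is a maximal set of consecutive elements. For $\ell\le14$, the kernel
\begin{equation}\label{run}
P_{h/2}A^{(k)}\cdots A^{(k+\ell-1)}P_{h/2}
\end{equation}
is obtained from $P_{h/2}A_{\ell h}P_{h/2}$ by centering each block. Its $[w_0]$-norm is therefore at most $C\eps$. So the sets with $|I|\le14$ and at least two runs contribute at most $Cn^{14}\eps^2=o(\eps)$.

It remains to treat single runs. Define, on a window of length $16h$,
\[
N_k:=\sum_{\ell=1}^{14}P_hA^{(k)}\cdots A^{(k+\ell-1)}P_{(15-\ell)h}.
\]
The single runs contribute $\sum_{k=1}^n\iint f_kN_k$ to $X_{nh}$, minus a bounded number of runs that extend beyond block $n$. Here
\[
f_k(x,y)=\rho(a_k,x)\rho(b_k,y)/\rho((1+2\kappa)nh,0),
\]
and the distances $a_k,b_k$ from the window to the two ends are comparable to $nh$. We discard the extra runs and replace $f_k(x,y)$ by $\phi_k(x):=f_k(x,x)$. By Lemma~\ref{lem:avg}, both errors have an $L^2$ part at most $C\eps\sqrt R\,n^{-1/4}$ and an $L^1$ part at most $Cn\eps/w_0$. With $\nu_k:=N_k1$, we obtain
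\[
\Big\|X_{nh}-\sum_{k=1}^n\int\phi_k\nu_k\Big\|_{[w]}=o(\eps).
\]

\smallskip\noindent
\emph{Step 2. Truncation.} In $\nu_k(x)$, keep only the paths that stay within distance $R\sqrt h$ of $x$. Truncate the result at $\pm C_0u$, where $C_0$ is a large constant, and center it. Call this $\bar\nu_k(x)$. The field $\bar\nu$ is stationary and does not depend on $n$.

By our description of \eqref{run}, $\nu_k(x)$ is a signed sum of boundedly many averages of conditional expectations of copies of $X_{\ell h}$, $\ell\le14$. Lemma~\ref{lem:tail} and Jensen's inequality give $\|\nu_k(x)-\bar\nu_k(x)\|_1\le Cu^{-2}$. Moreover $\|\bar\nu_k(x)\|_2\le C\eps+C(u\eps/w_0)^{1/2}\le C\eps$. Since $wnu^{-2}=o(\eps)$,
\begin{equation}\label{lin}
\|X_{nh}-T_n\|_{[w]}=o(\eps),\qquad\text{where }T_n:=\sum_{k=1}^n\int\phi_k\bar\nu_k .
\end{equation}

\smallskip\noindent
\emph{Step 3. Comparing two scales.} The covariance $\Gamma(j,x):=\E[\bar\nu_0(0)\bar\nu_j(x)]$ is bounded by $C\eps^2$. It vanishes if $|j|\ge16$ or $|x|>2R\sqrt h$. Let $v:=h^{-1/2}\sum_j\int\Gamma(j,x)\dd x$, and set $\phi_k=0$ for $k\notin[1,n]$. Then
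\begin{align*}
\E[T_n^2]&=v\sqrt h\sum_k\|\phi_k\|_2^2-\frac12\sum_{k,k'}\iint(\phi_k(x)-\phi_{k'}(x'))^2\,\Gamma(k'-k,x'-x)\,\dd x\,\dd x'\\
&=c_nv\sqrt n+O(\eps^2R^3n^{-1/2}),
\end{align*}
where $c_n$ lies between two positive absolute constants. The error is $o(\eps^2)$.

By the hypothesis in \eqref{grow}, together with \eqref{clip} and \eqref{lin},
\[
\eps/2\le\|T_K\|_2+(u\eps/w)^{1/2}+o(\eps)=\|T_K\|_2+o(\eps).
\]
Hence $v\sqrt K\ge c\eps^2$, and therefore $\|T_{LK}\|_2\ge cL^{1/4}\eps$.

Write $T=T_{LK}$. We have $\|T\|_\infty\le CLKu\le w\|T\|_2$. Any splitting $T=X'+X''$ satisfies $\|T\|_2^2\le\|T\|_2\|X'\|_2+\|T\|_\infty\|X''\|_1$. So $\|T\|_{[w]}\ge\|T\|_2$, and \eqref{grow} follows from \eqref{lin}.
\end{proof}

\subsection{Construction of the noise}
From now on $h$ is a negative power of two, and we apply Lemma~\ref{lem:avg} with $w=h^{-3/4}$ and $R=\log(1/h)$. Let $Q=[s,t)\times U$ be a rectangle and recall \eqref{xid}. Write $A^{(k)}=A_{kh,(k+1)h}$. Up to at most two boundary blocks, each of $L^1$ norm at most $C|U|h^{1/5}$,
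\[
\xi_{2h}(Q)-\xi_h(Q)=\sum_k\la\ind_U,A^{(2k)}A^{(2k+1)}1\ra+\sum_k\la P_h\ind_U-\ind_U,A^{(2k+1)}1\ra .
\]
The kernels in the first sum have norm at most $Ch^{2/5}$. In the second, they have norm at most $Ch^{1/5}$, and $\|F_k\|_1+\|F_k\|_2^2\le C\sqrt h$. Lemma~\ref{lem:avg} shows that $\xi_h(Q)$ converges in $L^1$, and that its limit $\xi(Q)$ satisfies
\begin{equation}\label{xirate}
\E|\xi_h(Q)-\xi(Q)|\le Ch^{1/10}(1+t-s)(1+|U|).
\end{equation}

The function $Q\mapsto\xi(Q)$ is additive and centered. By \eqref{xirate}, it is $L^1$-continuous in the corners of $Q$. It is invariant in law under spatial and dyadic time translations, hence under all translations. Paths that move a fixed distance during one block have mass $o(h)$. So $\xi(Q)$ is $\cF_V$-measurable for every open $V$ containing the closure of $Q$. By (P3) and continuity, disjoint rectangles give independent variables. Thus $\xi$ is a centered L\'evy white noise, and its restriction to any open set $V$ is $\cF_V$-measurable.

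The variable $\xi([0,1)\times U)$ is a limit of sums of i.i.d.\ terms bounded below by $-|U|$. So the L\'evy measure has no mass below $-|U|$. Since $|U|$ is arbitrary, all jumps are positive, and $\xi$ is admissible.

\subsection{Proof of Theorem~\ref{main} for $d=1$}
Let $Z':=Z^\xi$, and use primes for the objects built from it. By Proposition~\ref{prop:levy}, everything above applies to $Z'$. By Lemma~\ref{lem:rec}, its noise is $\xi$. The restrictions of $M^\xi$ to paths in $V$ are $\cF_V$-measurable. So Lemma~\ref{lem:avg} holds for products that contain both $Z$ and $Z'$, and it remains true after any shear.

Put $D:=Z-Z'$. If a dyadic interval $J$ has halves $J_1$ and $J_2$, then
\[
D_J=D_{J_1}P+PD_{J_2}+H_J,\qquad H_J:=D_{J_1}A_{J_2}+A'_{J_1}D_{J_2}.
\]
Iterating inside a dyadic interval $I$ of length $t$ gives
\begin{equation}\label{sew}
D_I=\sum_{J\subset I,\ |J|=h}PD_JP+\sum_{J\subset I,\ |J|>h}PH_JP .
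\end{equation}
Suppose that for some $\alpha\ge1/5$ and all small dyadic $J$,
\begin{equation}\label{ind}
\|D_J\|_{[|J|^{-3/4}]}\le C|J|^\alpha .
\end{equation}
Proposition~\ref{prop:rate} gives this for $\alpha=1/5$.

\smallskip\noindent
\emph{The second sum in \eqref{sew}.} Evaluate it at given endpoints and divide by the heat kernel. After a shear, both endpoints are $0$. Consider the $t/\ell$ terms with $|J|=\ell$, for which $\|H_J\|_{[\ell^{-3/4}]}\le C\ell^{\alpha+1/5}$. We bound the first and last terms directly. To the others we apply Lemma~\ref{lem:avg}, with $F_k(x)\le C\tau^{-1/2}e^{-x^2/C\tau}$, where $\tau$ is the distance from $J$ to the boundary of $I$. The $L^2$ part and the $L^1$ part are at most
\[
C|\log\ell|^{1/2}(t/\ell)^{1/4}\ell^{\alpha+1/5}\qquad\text{and}\qquad C(t/\ell)\,\ell^{\alpha+19/20},
\]
respectively. Both are summable over dyadic $\ell\le t$. So the second sum has $[t^{-3/4}]$-norm at most $Ct^{\alpha+1/6}$, uniformly in $h$.

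\smallskip\noindent
\emph{The first sum in \eqref{sew}.} We show that for fixed endpoints $x_0,y_0$ it tends to $0$ in $L^1$. Take $I=[0,t]$, and let $r$ be a small power of two. By \eqref{sew} on $[0,r]$ and $[t-r,t]$, and the bound just proved, the blocks in these two intervals contribute $O(r^{1/5})$, uniformly in $h$. In each remaining block, replace the factor $\rho(t-(k+1)h,y_0-y)$ by $\rho(t-kh,y_0-x)$. The function $F_k$ of the error is $O(\sqrt h)$ with Gaussian decay, so the error vanishes by Lemma~\ref{lem:avg}. What is left is $\xi_h(\phi)-\xi'_h(\phi)$, where
\[
\phi(s,x):=\ind_{[r,t-r)}(s)\,\rho(s,x-x_0)\,\rho(t-s,y_0-x).
\]
This $\phi$ is a signed mixture of indicators of rectangles, and the mixing measure integrates $1+|U|$. By \eqref{xirate} for $Z$ and $Z'$, the difference tends to $0$.

\smallskip
Thus \eqref{ind} for $\alpha$ implies \eqref{ind} for $\alpha+1/6$. In particular it holds for some $\alpha>1$. Replacing $Z$ by $Z'$ one block at a time then gives $\|D_I\|_{[1]}\le C(t/h)h^\alpha\to0$. So $Z=Z'$ on dyadic intervals, and everywhere by (P2) and $L^1$-continuity.\qed

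\section{Dimension two and higher}\label{sec:two}

In this section $M$ is a continuum polymer, and either $d=2$, or $d\ge3$ and \eqref{rate} holds. We set $\theta:=2/d$. The assumption \eqref{rate} is used only in Lemma~\ref{lem:dini}.

\subsection{The size-biased measure}
Given a horizon $T$, define a probability on pairs (environment, path) by
\[
\tP_x(\dd\omega,\dd B):=\P(\dd\omega)\int M_{0,T}^{x,y}(\dd B)\,\dd y .
\]
The path $B$ is a Brownian motion, which we call the \emph{spine}. The environment has density $Z_{0,T}1(x)$ with respect to $\P$.

Cut $[0,T]$ into blocks. By (P2) and (P3), the blocks (environment and spine) are independent given the positions of $B$ at the cut points. The environment in a block $[s,t]$ then has density $W_{s,t}(B_s,B_t)$. Without conditioning, the blocks seen from their starting points $B_s$ are independent, and their laws depend only on their lengths.

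For an interval $J$, let $M_J:=\iint M_J^{x,y}\dd x\,\dd y$. Let $M_J^o$ be its restriction to the paths that never meet $B$, and let $Z^o_J$ be the corresponding kernel. The superscript $c$ refers in the same way to the paths that do meet $B$.

\begin{lemma}\label{lem:spine}
Given $B$, the family $(M^o_J)$ has the law of $(M_J)$ under $\P$. Moreover, let $U$ and $V$ be disjoint finite unions of rational open boxes. On the event that the graph of $B$ lies in $V$, the $\sigma$-fields $\cF_U$ and $\cF_V$ are independent given $B$.
\end{lemma}

\begin{proof}
Let $F$ and $F'$ be bounded and measurable for $\cF_U$ and $\cF_V$. Let $G$ be bounded and carried by paths in $V$. By (P3), $\tE_x[FF'G(B)]=\E[F]\,\tE_x[F'G(B)]$. This proves the second claim, and shows that $\cF_U$ keeps its original law given $B$.

Now let $U$ increase to the complement of the graph of $B$. We see that for almost every $B$, the family $(M_J^o)$ has the law that it has under $\P$. Under $\P$, the paths that meet $B$ have zero mass. This follows from (P1), because two independent Brownian motions do not meet when $d\ge2$.
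\end{proof}

On a block $J$ of small length $h$, call a path \emph{tame} if it stays within distance $\sqrt h\log(1/h)$ of its starting point. The probability that a Brownian motion is not tame decays faster than any power of $h$. Let $C_J$ be the kernel of the tame paths that meet $B$, set to zero if $B$ is not tame on $J$. The \emph{contact mass} of $J$ is
\[
\zeta_J:=\iint C_J(x,y)\,\dd x\,\dd y .
\]
Contact masses of disjoint blocks are independent, and we write $\zeta_h$ when only the law matters.

\subsection{A Dini condition}

\begin{lemma}\label{lem:dini}
There is $r_0>0$ such that the non-decreasing function
\[
g(r):=\sup_{h\le r^2}h^{-1}\,\tE[\zeta_h^\theta\wedge r]
\]
satisfies $\int_0^{r_0}g(r)\frac{\dd r}r<\infty$. Moreover $\lim_{N\to\infty}\limsup_{h\to0}h^{-1}\tP(\zeta_h>N)=0$.
\end{lemma}

\begin{proof}
Let $e(r):=\sup_h(r/h)\,\tE[(\zeta_hr^{-d/2})\wedge1]$, where $h\le r$ and $h\log^2h\le r$. We first prove that for small $r$,
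\begin{equation}\label{dini}
\sum_{j\ge0}e(2^{-j}r)\le C\eta(4r).
\end{equation}
Work under $\tP_0$ with $T=4r$, and write $\eta=\eta(T)$. Let $r_j:=2^{-j}r$ for $0\le j\le j_1$. Choose for each $j$ a length $h_j$ allowed in the definition of $e(r_j)$, and pack $[r_j,2r_j]$ with $\lfloor r_j/h_j\rfloor$ blocks of that length.

Let $\Delta$ be the mass of the paths from $(0,0)$ that meet $B$ during $[r_{j_1},T]$. With $Y_t:=Z_{0,t}1(0)$,
\[
\Delta=Y_T-\la Z_{0,r_{j_1}}(0,\cdot),Z^o_{r_{j_1},T}1\ra .
\]
For $t\le T$ we have $\tE[|Y_t-1|\wedge1]=\E[Y_t(|Y_t-1|\wedge1)]\le2\eta$. By Lemma~\ref{lem:spine}, the last term above is $Y_{r_{j_1}}$ times a variable whose conditional $L^1$ distance from $1$ is at most $\eta$. Hence $\tE[\Delta\wedge1]\le C\eta$.

For a lower bound, we sort the paths by their last contact. Let $J=[s,t]$ be one of the blocks in $[r_j,2r_j]$. The paths counted in $C_J$ that avoid $B$ on $[t,T]$ have mass
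\[
\iint Z_{0,s}(0,x)\,C_J(x,y)\,Z^o_{t,T}1(y)\,\dd x\,\dd y\ \ge\ c\,r_j^{-d/2}\zeta_J\chi_J .
\]
Here $\chi_J\in[0,1]$ is the average under $C_J/\zeta_J$ of
\[
\ind_{\{|B_s|\le\sqrt{r_j}\}}\,(W_{0,s}(0,x)\wedge1)\,(Z^o_{t,T}1(y)\wedge1),
\]
and we used that $|x-B_s|\le2\sqrt{r_j}$ on the support of $C_J$. Condition on $B_s$ and on the block $J$. Then $W_{0,s}(0,x)<\frac12$ has probability at most $3\eta$, and $Z^o_{t,T}1(y)<\frac12$ has probability at most $2\eta$. So $\tE[\chi_J\mid\zeta_J]\ge c$ on $\{\zeta_J>0\}$.

Different blocks give disjoint sets of paths. Put
\[
a_J:=(\zeta_Jr_j^{-d/2})\wedge1,\qquad m:=\sum_J\tE[a_J],\qquad S:=\sum_Ja_J\chi_J .
\]
Then $\Delta\ge cS$ and $cm\le\tE[S]\le m$. Since the $a_J$ are independent, $\tE[S^2]\le m^2+m$. By Cauchy--Schwarz,
\[
C\eta\ge\tE[S\wedge1]\ge\frac{\tE[S]^2}{\tE[S+S^2]}\ge\frac{c\,m}{m+2}.
\]
For small $\eta$ this gives $m\le C\eta$, and \eqref{dini} follows.

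Repeat the argument with $j_1=0$, with $a_J=\ind_{\{\zeta_J>N\}}$, and with $\ind_{\{\chi_J\ge c/2\}}$ in place of $\chi_J$. It gives $m/(m+2)\le C\,\tP(Y_T\ge cN)$, which proves the last claim of the lemma.

If $d=2$, then $g(r)\le e(r)$ for small $r$, and we are done. If $d\ge3$, let $h\le r^2$ and $r':=h\log^2h$. Split the range of $\zeta_h^\theta$ dyadically above $r'$, and use Jensen's inequality below $r'$. By \eqref{dini} and \eqref{rate},
\[
h^{-1}\tE[\zeta_h^\theta\wedge r]\le e(r')^\theta\log^2h+2\sum_{j\ge0:\ 2^jr'\le r}e(2^jr')\le C|\log r|^{-2}.\qedhere
\]
\end{proof}

\subsection{Truncated moments of the critical order}
For $w\ge1$, let $\Psi=\Psi_w$ be the even convex function with $\Psi(0)=0$ and $\Psi'(x)=(x\wedge w)^\theta$ for $x\ge0$. For $a\ge0$,
\[
\Psi(x)\le x\Psi'(x)\le2\Psi(x),\quad\Psi(ax)\le(a+a^{1+\theta})\Psi(x),\quad|\Psi'(x)-\Psi'(y)|\le2\Psi'(|x-y|).
\]
The last bound gives $\Psi(x+y)\le\Psi(x)+\Psi'(x)y+2\Psi(y)$. Hence martingale differences $\Delta_i$ satisfy the von Bahr--Esseen inequality
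\begin{equation}\label{vbe}
\E\,\Psi\Big(\sum\Delta_i\Big)\le2\sum\E\,\Psi(\Delta_i).
\end{equation}

Let $\nu,f\ge0$ be bounded, with $\nu$ integrable. Let $X$ be the contribution of the tame paths to $\la\nu,Z_hf\ra$. By Lemma~\ref{lem:spine},
\[
\E[(X-\E X)\Psi'(X-\E X)]=\int\nu(x)\,\tE_x\Big[f(B_h)\ind_{\{B\text{ tame}\}}\big(\Psi'(X^o+X^c-\E X)-\Psi'(X^o-\E X)\big)\Big]\dd x .
\]
When $B$ is tame, $X^c\le\|\nu\|_\infty\|f\|_\infty\zeta_h$. Therefore
\begin{equation}\label{smooth}
\E\,\Psi(X-\E X)\le2\|\nu\|_1\|f\|_\infty\,\tE\big[\big((\|\nu\|_\infty\|f\|_\infty\zeta_h)\wedge w\big)^\theta\big].
\end{equation}
The next proposition extends this control from bounded densities to point masses.

\begin{proposition}\label{prop:point}
With $w=h^{-d/3}$, we have $\E\,\Psi_w(W_h-1)\to0$ as $h\to0$.
\end{proposition}

\begin{proof}
Fix a large $w$. The function $\alpha(h):=\sup_{h'\le h}\E\Psi(W_{h'}-1)$ is continuous and vanishes at $0$. Put $\bar g(\ell):=g(\ell^{1/3})+\ell$. We shall find $\alpha_0$ and $C$, independent of $w$, such that
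\begin{equation}\label{boot}
h\le w^{-3/d}\ \text{ and }\ \alpha(h)\le\alpha_0\quad\Longrightarrow\quad\E\Psi(W_h-1)\le C\sum_{j\ge0}\bar g(2^{-j}h).
\end{equation}
By Lemma~\ref{lem:dini}, the right side tends to $0$ with $h$. So the proposition follows from \eqref{boot} by continuity. Assume the left side of \eqref{boot}.

\smallskip\noindent
\emph{Step 1. Stopping.} Let $f_s(x):=\rho(h-s,x)/\rho(h,0)$ and consider the martingale $N_s:=\la Z_{0,s}(0,\cdot),f_s\ra$, which runs from $1$ to $W_h$. Take the times \eqref{whit} and set $\Delta_i:=N_{t_{i+1}}-N_{t_i}$ for $-i_0\le i<i_0$. For each such $i$, introduce the times $s_k:=t_i-2^{-k-1}\ell_i$, $k\ge0$, which increase to $t_i$. Let $\tau$ be the first of all these times $t_i$ and $s_k$ at which $N>2w$. Let $\tau'$ be the first $t_i\ge\tau$, with $\tau'=t_{i_0}$ if $\tau=\infty$. (Stopping at a high level is used for lattice polymers in \cite{Junk22}.)

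By optional stopping,
\[
\E[\Psi(N_{t_{i_0}}-1);\tau<\infty]\le w^\theta\,\E[N_\tau+1;\tau<\infty]\le6\,\E[\Psi(N_\tau-1);\tau<\infty]\le6\,\E\Psi(N_{\tau'}-1).
\]
With \eqref{vbe}, this gives
\[
\E\Psi(N_{t_{i_0}}-1)\le14\,\E\Psi(N_{t_{-i_0}}-1)+14\sum_i\E[\Psi(\Delta_i);\tau>t_i].
\]
Letting $i_0\to\infty$, we see that \eqref{boot} follows from
\begin{equation}\label{incr}
\E[\Psi(\Delta_i);\tau>t_i]\le C\,\bar g(2\ell_i).
\end{equation}

\smallskip\noindent
\emph{Step 2. Peeling off bounded densities.} Fix $i$. Let $\mu_0:=Z_{0,s_0}(0,\cdot)$, and for $k\ge1$ let
\[
\nu_k:=(\mu_{k-1}Z_{s_{k-1},s_k})\wedge(2\mu_{k-1}P_{s_k-s_{k-1}}),\qquad\mu_k:=\mu_{k-1}Z_{s_{k-1},s_k}-\nu_k .
\]
The remaining mass $m_k:=\la\mu_k,f_{s_k}\ra$ is at most $N_{s_k}$. Given the past at time $s_{k-1}$, it is at most $m_{k-1}$ times an average of copies of $(W_{s_k-s_{k-1}}-2)_+$. Hence $\E[m_k]\le\alpha_0^k$. Also $x^{1+\theta}\le C\Psi(x)$ on $[0,2w]$. By Jensen's inequality, the quantities $b_k:=\E[m_k+m_k^{1+\theta};\tau>s_k]$ satisfy
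\begin{equation}\label{bk}
b_0\le C,\qquad b_k\le C\alpha_0\,b_{k-1}.
\end{equation}
Since $\E[m_k]\to0$, we have in $L^1$
\[
\Delta_i=\sum_{k\ge1}\Delta_{i,k},\qquad\Delta_{i,k}:=\la\nu_k,Z_{s_k,t_i}A_{t_i,t_{i+1}}f_{t_{i+1}}\ra .
\]

\smallskip\noindent
\emph{Step 3. Bounding each piece.} Condition on the past at time $s_k$. Write $\nu_k=2\chi\cdot(\mu_{k-1}P_{s_k-s_{k-1}})$ with $0\le\chi\le1$. Then $\Delta_{i,k}$ is $m_{k-1}$ times an average over $x$ of the variables $\la\nu,Z_{s_k,t_i}A_{t_i,t_{i+1}}f\ra$, where
\[
\nu=2\chi\,\rho(s_k-s_{k-1},\cdot-x),\qquad f=f_{t_{i+1}}/f_{s_{k-1}}(x).
\]
By (P4) we may take $x=0$, at the cost of translating $\chi$. Let $\ell:=t_{i+1}-s_k\le2\ell_i$. Then $\|\nu\|_1\le2$, $\|\nu\|_\infty^\theta\le C2^k/\ell$ and $\|f\|_\infty\le C$. Also $w^\theta\ell\le\ell^{1/3}$. So \eqref{smooth} gives
\[
\E\Psi(\la\nu,A_{s_k,t_{i+1}}f\ra)\le C2^k\bar g(\ell),
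\]
where the term $\ell$ in $\bar g$ covers the paths that are not tame. Our variable is $\la\nu,A_{s_k,t_{i+1}}f\ra$ minus its conditional expectation at time $t_i$, so it obeys the same bound. Hence
\[
\E[\Psi(\Delta_{i,k});\tau>s_{k-1}]\le C2^kb_{k-1}\,\bar g(2\ell_i).
\]
By convexity, $\Psi(\Delta_i)\le\sum_k2^{k+1}\Psi(\Delta_{i,k})$. If $\alpha_0$ is small, \eqref{bk} now gives \eqref{incr}.
\end{proof}

Call a block $[s,t]$ of length $\delta$ \emph{mild} if $W_{s,t}(B_s,B_t)\le2w$, where $w=\delta^{-d/3}$.

\begin{cor}\label{cor:mild}
A block fails to be mild with $\tP$-probability at most $C\delta^{2/3}$. There is $\eta_\delta\to0$ such that, for every function $p\ge0$,
\begin{equation}\label{mild}
\tE\Big[\Big(\iint p\,C_{[s,t]}\Big)^\theta\,\ind_{\{\text{mild}\}}\ \Big|\ B_s,B_t\Big]\le\eta_\delta\Big(\iint p\,P_\delta\Big)^\theta .
\end{equation}
\end{cor}

\begin{proof}
The probability is $\E[W_\delta;W_\delta>2w]\le Cw^{-\theta}$. For \eqref{mild}, normalize so that $\iint pP_\delta=1$, and let $X:=\iint pZ_{s,t}$. Then $\iint pC_{[s,t]}\le|X-1|+|X^o-1|$. By Lemma~\ref{lem:spine}, the second term contributes at most $\eta(\delta)^\theta$. With $W=W_{s,t}(B_s,B_t)$ and the endpoints frozen, the first contributes
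\[
\E[W|X-1|^\theta;W\le2w]\le\eta(\delta)^\theta+C\,\E[\Psi(W-1)+\Psi(X-1)].
\]
Here we used $(a\wedge2w)b^\theta\le C(\Psi(a)+\Psi(b))$. Conclude with Jensen's inequality and Proposition~\ref{prop:point}.
\end{proof}

\subsection{Contacts occur at finitely many atoms}
Fix a dyadic $T\le1$, a continuous compactly supported probability density $\mu$, and a continuous $f\not\equiv0$ with $0\le f\le1$. Let $X:=\la\mu,Z_{0,T}f\ra$, and work under $\tP:=\int\mu(x)\tP_x\,\dd x$. Cut $[0,T]$ into blocks of dyadic length $\delta$, indexed by $k$.

For a set $I$ of blocks, define $X_I$ like $X$, with the kernel $C_k$ in the blocks of $I$ and $Z^o_k$ in the others. With probability tending to one, $B$ is tame in every block. The paths that fail to be tame in some block have vanishing mass in $L^1(\P)$, hence in $\tP$-probability. Therefore
\begin{equation}\label{expand}
X-\sum_IX_I\longrightarrow0\quad\text{in $\tP$-probability as }\delta\to0 .
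\end{equation}
Let $I_a:=\{k:\zeta_k>a\}$.

\begin{proposition}\label{prop:finite}
The sum $\sum_{I\not\subset I_a}X_I$ tends to $0$ in $\tP$-probability when $\delta\to0$ and then $a\to0$.
\end{proposition}

\begin{proof}
We take a fractional moment on a good event attached to the spine, as is often done for multiplicative chaos \cite{Ber17}.

\smallskip\noindent
\emph{Step 1. The good event.} Let $u_k:=\zeta_k^\theta\wedge1$. By Lemma~\ref{lem:dini}, $\tE[u_k]\le C\delta$. Given $\eps,r_1\in(0,1)$ and $N\ge1$, let $\mathcal G$ be the event that:
\begin{itemize}
\item[(a)] of any two adjacent blocks, at least one is mild;
\item[(b)] $|k-l|\delta\ge\eps u_ku_l$ for all $k\ne l$;
\item[(c)] all $\zeta_k\le N$, and at most $N$ blocks have $u_k>r_1$.
\end{itemize}
By Corollary~\ref{cor:mild}, (a) fails with probability $O(\delta^{1/3})$. Condition (b) fails with probability at most $2\eps\,\tE[u_k]^2/\delta^2\le C\eps$. For given $r_1$, Lemma~\ref{lem:dini} shows that (c) fails with probability at most $\eps$ if $N$ is large and $\delta$ is small. So it is enough to work on $\mathcal G$, for each $\eps$, for one $r_1=r_1(\eps)$, and for each $N$.

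\smallskip\noindent
\emph{Step 2. Reduction to roots.} Let $I\ne\emptyset$. Its \emph{roots} are its non-mild elements, together with the first element of each run that has only mild elements. On $\mathcal G$, the set of roots $\cR=\{k_1<\dots<k_m\}$ has no adjacent elements. All elements of $I\setminus\cR$ are mild.

Fix such a pair $(I,\cR)$. Condition on the positions of $B$ at the multiples of $\delta$ and on the blocks in $\cR$. Integrate the other blocks one at a time. Use \eqref{mild} for those in $I\setminus\cR$, and Jensen's inequality with Lemma~\ref{lem:spine} for the rest. Each of these kernels becomes $P_\delta$. Bounding the heat kernels between roots by their maxima, we get
\[
\tE\big[X_I^\theta\,\ind_{\{I\setminus\cR\text{ mild}\}}\ \big|\ (\zeta_k)_{k\in\cR}\big]\le\eta_\delta^{|I\setminus\cR|}\,C^m\prod_{j=1}^m\zeta_{k_j}^\theta\prod_{j=2}^m\frac1{(k_j-k_{j-1})\delta}.
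\]
The set $I$ is built from $\cR$ by attaching an interval to each side of each root. So for fixed $\cR$ and $\eta_\delta\le\frac12$, we have $\sum_{I\ne\cR}\eta_\delta^{|I\setminus\cR|}\le2\eta_\delta4^m$. If $I\not\subset I_a$, then either $I\ne\cR$ or some root has $\zeta_k\le a$.

\smallskip\noindent
\emph{Step 3. Summing over positions.} The variables $\zeta_{k_j}$ are i.i.d. Fix their values $z_1,\dots,z_m$ and put $v_j:=z_j^\theta\wedge1$. Let $L(v):=1+\log\frac1{\delta\vee\eps v^2}$. The sum over the positions allowed by (b) satisfies
\[
\sum_{k_1<\dots<k_m}\ \prod_{j=2}^m\frac1{(k_j-k_{j-1})\delta}\le\prod_{j=1}^m\frac{2L(v_j)}\delta .
\]
To see this, sum first over the position $k$ of the root with the smallest $v_j$. By (b), it is at time distance at least $\delta\vee\eps v_j^2$ from its neighbors $k_-$ and $k_+$. The identity
\[
\frac1{(k-k_-)(k_+-k)}=\frac1{k_+-k_-}\Big(\frac1{k-k_-}+\frac1{k_+-k}\Big)
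\]
removes this root at the cost of a factor $2L(v_j)/\delta$. A first or last root is removed in the same way, and we iterate. (Compare the integration of small jumps in \cite[Section 6.6]{BCL23}.)

Define the measure $\Lambda_\delta(\dd z):=\delta^{-1}z^\theta L(z^\theta\wedge1)\ind_{\{z\le N\}}\tP(\zeta_\delta\in\dd z)$. Since $x\mapsto x^\theta$ is subadditive, we have shown that
\begin{equation}\label{series}
\tE\Big[\Big(\sum_{I\not\subset I_a}X_I\Big)^\theta;\mathcal G\Big]\le\sum_{m\ge1}C_1^m\int\big(\eta_\delta+\ind_{\{\min_jz_j\le a\}}\big)\ind_{\{\#\{j:\,v_j>r_1\}\le N\}}\prod_{j=1}^m\Lambda_\delta(\dd z_j),
\end{equation}
where $C_1$ does not depend on $\eps$, $r_1$ or $N$.

\smallskip\noindent
\emph{Step 4. Conclusion.} Let $r$ be small, $\delta\le r^2$ and $v\le r$. Then $vL(v)\le C_\eps\int_{\sqrt\delta}^{\sqrt r}(v\wedge s)\frac{\dd s}s$. Therefore
\begin{equation}\label{unif}
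\Lambda_\delta(\{z^\theta\le r\})\le C_\eps\int_0^{\sqrt r}g(s)\,\frac{\dd s}s .
\end{equation}
Choose $r_1$ so that this is at most $1/(2C_1)$ for $r=r_1$. The total mass of $\Lambda_\delta$ stays bounded as $\delta\to0$. Hence \eqref{series} is at most $C_{\eps,N}(\eta_\delta+\Lambda_\delta([0,a]))$. By \eqref{unif}, this vanishes in the stated limit.
\end{proof}

\subsection{Proof of Theorem~\ref{main} for $d=2$ and of Theorem~\ref{high}}\mbox{}

\smallskip\noindent
\emph{Step 1. The L\'evy measure.} By Lemma~\ref{lem:dini}, the measures $\delta^{-1}(z\wedge1)\tP(\zeta_\delta\in\dd z)$ are bounded and tight on $(0,\infty)$ as $\delta\to0$. So there are a sequence of dyadic $\delta\to0$ and a measure $\lambda$ such that
\begin{equation}\label{lam}
\delta^{-1}\tE[\chi(\zeta_\delta)]\longrightarrow\int\chi(z)\,z\,\lambda(\dd z)
\end{equation}
for all continuous $\chi$ with $|\chi(z)|\le C(z\wedge1)$. In particular $\int(z\wedge z^2)\lambda(\dd z)<\infty$. By \eqref{unif} and Fatou's lemma, $(0,\lambda)$ is admissible.

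\smallskip\noindent
\emph{Step 2. The noise.} We show that under $\P$, $\xi_\delta$ converges in law to the noise with characteristics $(0,\lambda)$. Let $\varphi\ge0$ be continuous and compactly supported on $\R^d$. Let $U$ be the centered contribution of the tame paths to $\la\varphi,Z_\delta1\ra$. It is bounded below, and it differs from $\la\varphi,A_\delta1\ra$ by $o(\delta)$ in $L^1$. By Lemma~\ref{lem:spine}, for $s\in[0,1]$,
\[
\partial_s\E[e^{-sU}]=\int\varphi(x)\,\tE_x\big[\ind_{\{B\text{ tame}\}}\,e^{-sU^o}(1-e^{-sU^c})\big]\dd x .
\]
Here $U=U^o+U^c$, and $U^c=(\varphi(x)+o(1))\zeta_\delta$ when $B$ is tame.

We claim that $\tE_x[(|U^o|\wedge1)(\zeta_\delta\wedge1)]=o(\delta)$. Split $U^o=U_{\rm near}+U_{\rm far}$, according to whether the path starts within distance $r$ of $x$. By (P3), the contribution of $U_{\rm far}$ factorizes and is at most $C\eta(\delta)\delta$. By Lemma~\ref{lem:spine} and \eqref{smooth} with $w=1$, the contribution of $U_{\rm near}$ is at most
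\[
C\eps\delta+\tP_x(|U_{\rm near}|>\eps)\le C\eps\delta+C_\eps r^d\delta .
\]
Letting $\delta$, then $r$, then $\eps$ tend to $0$ proves the claim. So the factor $e^{-sU^o}$ may be dropped, and \eqref{lam} gives
\[
\E[e^{-\la\varphi,A_\delta1\ra}]=1+\delta\iint(e^{-z\varphi(x)}-1+z\varphi(x))\,\lambda(\dd z)\,\dd x+o(\delta).
\]
This is uniform over the time slices $\varphi=\phi(t,\cdot)$ of a continuous compactly supported $\phi\ge0$. Multiplying over the blocks shows that the Laplace transforms of $\xi_\delta(\phi)$ converge to the required ones. The variables $\xi_\delta(\phi)$ and their limit are centered, and $\E[e^{-\xi_\delta(\phi)}]$ is bounded. Hence $\xi_\delta(\phi)$ is uniformly integrable.

Regard $Z$ as a countable family of kernels in $L^1(e^{-|x|}\dd x\,\dd y)$, indexed by the intervals with dyadic endpoints. Test $\xi_\delta$ against a countable dense set of smooth $\phi\ge0$. Along a subsequence, $(Z,\xi_\delta)$ converges in law to a pair $(Z,\xi)$. The restrictions of this pair to disjoint time intervals are independent. We shall prove that $Z=Z^\xi$. Lemma~\ref{lem:rec} then shows that $\xi$ is a function of $Z$, so that it is defined on the original probability space.

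\smallskip\noindent
\emph{Step 3. The size-biased law of $(X,\xi)$.} Return to $\tP$, and restrict the noise to times in $(0,T)$. The blocks are i.i.d.\ and satisfy \eqref{lam}. So $B$ and the marks $(k\delta,\zeta_k)$ converge jointly to a Brownian motion and an independent Poisson process of intensity $\dd t\,z\lambda(\dd z)$. Let $\Pi=\Pi_B$ be the corresponding atoms on $B$. Let $\xi^o_\delta$ be defined by \eqref{xid} from $Z^o$. By Lemma~\ref{lem:spine}, $(Z^o,\xi_\delta^o)$ converges in law to $(Z,\xi)$.

These two limits are independent. Indeed, given $B$, take a thin neighborhood $V$ of its graph and a large set $V'$ disjoint from $V$, as in Lemma~\ref{lem:spine}. For small $\delta$, the marks are determined by $B$ and $\cF_V$. Restricting $Z^o$ to the paths in $V'$ changes it little in $L^1$. By Step 2, cutting a test function $\phi$ off near $V$ changes $\xi^o_\delta(\phi)$ little in probability. After these changes, and after discarding the paths that are not tame, we have $\cF_{V'}$-measurable variables. Given $B$, they are independent of the marks.

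Now $\xi_\delta(\phi)-\xi_\delta^o(\phi)-\sum_k\phi(k\delta,B_{k\delta})\zeta_k\to0$ in probability. The marks below $a$ have a total mean at most $g(a^\theta)$. So $\xi_\delta$ converges to $\xi+\Pi$, jointly with the above.

We claim that $X$ converges, also jointly, to
\[
X^\Pi:=\sum\ \prod_{i=1}^mz_i\iint\mu(x_0)f(x_{m+1})\prod_{i=1}^{m+1}Z_{t_{i-1},t_i}(x_{i-1},x_i)\,\dd x_0\,\dd x_{m+1}.
\]
The sum is over $m\ge0$ and all time-ordered sequences of atoms $(t_i,x_i,z_i)$ of $\Pi$, with $t_0=0$ and $t_{m+1}=T$. By \eqref{expand} and Proposition~\ref{prop:finite}, it is enough to show that $\sum_{I\subset I_a}X_I$ converges to the part of $X^\Pi$ with all $z_i>a$, when $\lambda(\{a\})=0$.

With probability close to one, $I_a$ has at most $N$ elements, their marks are at most $N$, and their times are separated by at least $1/N$. The expected number of sets $I\subset I_a$ with these properties is bounded. Take a dyadic grid of mesh $r\ll1/N$. In each grid interval that contains an element of $I$, replace the kernels $Z^o$ by heat kernels. Given $B$ and the blocks in $I$, this changes $X_I$ by at most $C_N\eta(r)$ in $L^1$. The same replacement in $X^\Pi$ obeys the same bound. After the replacement, each $C_k$ is tested against two heat kernels. It has mass $\zeta_k$ and concentrates at $(B_{k\delta},B_{k\delta})$. So the modified sums converge, by the continuous mapping theorem. Letting $r\to0$ proves the claim.

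By the definition of $\tP$, we have $\E[X\,F(X,\xi_\delta)]=\tE[f(B_T)F(X,\xi_\delta)]$. In the limit,
\begin{equation}\label{stein}
\E[X\,F(X,\xi)]=\E[f(B_T)\,F(X^\Pi,\xi+\Pi)].
\end{equation}
This holds for bounded continuous $F$, and hence for all measurable $F\ge0$.

\smallskip\noindent
\emph{Step 4. The polymer is a function of the noise.} Let $\Phi(\xi):=\la\mu,Z^\xi_{0,T}f\ra$, which is positive. Take $F=F(\xi)$ in \eqref{stein} and compare with \eqref{bias}. This gives $\E[X\mid\xi]=\Phi(\xi)$. It holds for all $\mu$, $f$ and all dyadic intervals. By $L^1$-continuity, $\E[Z\mid\xi]=Z^\xi$ for all arguments.

Since disjoint time intervals are independent, $\E[X^\Pi\mid\xi,B,\Pi]$ is the series that defines $X^\Pi$, with $Z^\xi$ in place of $Z$. Consider the same series with $Z^{\xi,a}$ in place of $Z$, using only the atoms with $z_i\ge a$. By \eqref{trunc}, it equals $\la\mu,Z^{\xi+\Pi,a}_{0,T}f\ra$. Letting $a\to0$, Theorem~\ref{thA} and Fatou's lemma give
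\[
\E[X^\Pi\mid\xi,B,\Pi]\le\Phi(\xi+\Pi).
\]
Here we used that the law of $\xi+\Pi$ is absolutely continuous with respect to that of $\xi$, by \eqref{bias}.

Finally, take $F(x,\xi)=x/\Phi(\xi)$ in \eqref{stein}. We obtain $\E[X^2/\Phi(\xi)]\le\E[f(B_T)]=\E[X]$, and therefore
\[
\E\Big[\frac{(X-\Phi(\xi))^2}{\Phi(\xi)}\Big]=\E\Big[\frac{X^2}{\Phi(\xi)}\Big]-\E[X]\le0 .
\]
So $X=\Phi(\xi)$ a.s. Since $\mu$, $f$ and the dyadic interval are arbitrary, $Z=Z^\xi$, and $M$ is a version of $M^\xi$.\qed

\end{document}
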